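# Moduli spaces of $G_2$-instantons of minimal charge on generalised Kummer constructions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Y$ be a compact manifold with holonomy $G_2$, obtained by resolving a flat orbifold with Eguchi–Hanson spaces and close to the orbifold limit. We prove a sharp lower bound for the charge of a $PU(n)$ $G_2$-instanton on $Y$. On bundles of minimal charge, the moduli space of all $G_2$-instantons is compact. When the relevant flat connections on the orbifold are rigid, it is in bijection with them. For these bundles this confirms an expectation of Walpuski. As an example, we find a simply connected $Y$ and a non-flat $SO(3)$-bundle that carries exactly one $G_2$-instanton, which is irreducible and unobstructed.

## 1. Introduction

### 1.1 Motivation and background

Donaldson–Thomas [DT] and Donaldson–Segal [DS] proposed to count $G_2$-instantons. A count requires the whole moduli space. Wang [Wan] described the whole moduli space for pullback bundles over the product of a $6$-manifold and a circle, where the holonomy is smaller than $G_2$.

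On compact manifolds with holonomy exactly $G_2$, instantons have been constructed by gluing [Wal, SW, MNS, G]. These constructions do not say whether the same bundle carries other instantons, and Tian's compactness theorem [T] leaves room for bubbling and singularities. We know of no non-empty moduli space of non-flat irreducible $G_2$-instantons on such a manifold that has been determined in the literature.

Walpuski [Wal] built instantons on Joyce's generalised Kummer constructions from flat connections on the orbifold. In his introduction he expressed the expectation that, under suitable topological assumptions and near the orbifold limit, every instanton arises from a construction of this kind, so that the count might become computable. Ma [M] carried out the orbifold step by counting flat connections on $G_2$-orbifolds. The four-dimensional model is Kronheimer's computation on the Kummer surface [K].

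We identify a topological assumption, minimal charge, and prove the expected statement for Eguchi–Hanson resolutions and rigid flat connections. Sections 1.2–1.4 contain the definitions needed for the main theorem.

### 1.2 Building blocks for the resolved manifolds

On $\mathbb C^2\setminus 0$ put $r=|z|$ and $\sigma=r^{-2}\operatorname{Im}(\bar z_1dz_1+\bar z_2dz_2)$. Let $g_{FS}$ and $\omega_{FS}$ be the metric and area form pulled back from $\mathbb{CP}^1=S^2(\frac12)$, so that $d\sigma=2\omega_{FS}$. Let $X$ be the blow-up of $\mathbb C^2/\pm1$, with exceptional sphere $\Sigma$. For $t>0$ put $u=(r^4+t^4)^{1/4}$. The Eguchi–Hanson space $X_t$ is $X$ with the metric and Kähler form
$$\frac{u^4}{r^4}du^2+\frac{r^4}{u^2}\sigma^2+u^2g_{FS},\qquad \tfrac12d(u^2\sigma).$$
Radial functions are integrated against $\pi^2u^3du$. The closed form
$$\nu=d(t^2u^{-2}\sigma)=2t^2u^{-4}\omega^-,\qquad \omega^-=u^2\omega_{FS}-u\,du\wedge\sigma,$$
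is anti-self-dual, and
$$|\nu|=2\sqrt2\,t^2u^{-4},\qquad \int_\Sigma\nu=2\pi,\qquad \|\nu\|^2_{L^2}=2\pi^2. \tag{1.1}$$

**Definition 1.1.** Let $\Pi$ be a discrete cocompact group of isometries of $\mathbb R^7$ that preserves the flat $G_2$-form $\phi_0$. Assume that each component $S_j$ of the singular set $S$ of $O=\mathbb R^7/\Pi$ has a neighbourhood $(\mathbb R^3\times B^4_{3\zeta}/\pm1)/G_j$ on which
$$\phi_0=dy^{123}+\tfrac12dy^1\wedge d(r^2\sigma)+dy^2\wedge\operatorname{Re}(dz_1\wedge dz_2)-dy^3\wedge\operatorname{Im}(dz_1\wedge dz_2).$$
Here $G_j$ acts freely on $\mathbb R^3$, preserves $\phi_0$, and preserves $dy^1$ up to sign. The neighbourhoods are disjoint. Replacing $\mathbb C^2/\pm1$ by $X$ in each of them gives a closed manifold $Y$. We assume that $\pi_1(Y)$ is finite.

Let $D\subset Y$ be the preimage of $S$, and let $Y^*=Y\setminus D=O\setminus S$. Then $\pi_1(Y^*)=\Pi$. From now on $r$ is the distance to $S$ in $O$, and $u=(r^4+t^4)^{1/4}$ on all of $Y$. The *neck* $N_j$ is the component of $\{r\le\zeta\}$ over $S_j$.

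Fix a cut-off function $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For small $t$, the form
$$\phi_t=\phi_0+\tfrac12dy^1\wedge d\big(\chi(r/\zeta)(u^2-r^2)\sigma\big)$$
extends to a closed $G_2$-structure on $Y$. Its metric $g_t$ is locally the product $\mathbb R^3\times X_t$ on the necks, and is $O(t^4)$-close to the flat metric elsewhere.

**Definition 1.2.** Fix $K>0$. A torsion-free $G_2$-structure $\phi$ on $Y$ is *admissible at scale $t$* if, with respect to $g_t$,
$$\|\phi-\phi_t\|_{L^2}<Kt^4,\qquad \|\phi-\phi_t\|_{C^0}<Kt^{1/2},\qquad\|\nabla(\phi-\phi_t)\|_{L^{14}}<K. \tag{1.2}$$

This is an open condition. Joyce proved that for suitable $K$ and all small $t$ there is an admissible $\phi$ in the class $[\phi_t]$. See [J, Theorem 11.6.1]; the first and third bounds are among those established for the iteration in [J, §11.8]. Since $\pi_1(Y)$ is finite, an admissible $\phi$ has holonomy exactly $G_2$ [J, Proposition 10.2.2]. We write $\psi=*_\phi\phi$.

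### 1.3 Twisted bundles and $G_2$-instantons

Fix $n\ge2$ and $w\in H^2(Y;\mathbb Z_n)$. Represent $w$ by a Čech cocycle $c$ with values in the centre of $SU(n)$.

**Definition 1.3.** A *twisted bundle* $E$ is a system of $SU(n)$-valued transition functions with $g_{\alpha\beta}g_{\beta\gamma}g_{\gamma\alpha}=c_{\alpha\beta\gamma}$. Connections and isomorphisms are defined by the usual local formulae, with values in $\mathfrak{su}(n)$ and $SU(n)$. A connection $A$ is a *$G_2$-instanton* if $F_A\wedge\psi=0$. It is *irreducible* if $\operatorname{ad}E$ has no non-zero parallel section.

A twisted bundle determines a $PU(n)$-bundle with obstruction class $w$, and every such $PU(n)$-bundle arises in this way. If $H^1(Y;\mathbb Z_n)=0$, the two kinds of bundles with connection have the same isomorphism classes. The advantage of twisted bundles is that $\operatorname{Hom}(E,E')$ is an ordinary Hermitian vector bundle.

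We use the norm $|\xi|^2=\operatorname{tr}\xi^*\xi$ and put $c_2(E)=[\operatorname{tr}F_A\wedge F_A]/8\pi^2\in H^4(Y;\mathbb R)$. The deformation operator on $\Omega^0\oplus\Omega^1$ is
$$L_A(\xi,a)=\big(d_A^*a,\ d_A\xi+*(\psi\wedge d_Aa)\big).$$
It is elliptic and self-adjoint. An instanton is *unobstructed* if $L_A(0,a)=0$ implies $a=0$ for $\operatorname{ad}E$-valued $a$.

Choose a fibre $X$ in each neck. Over its sphere $\Sigma$, the $PU(n)$-bundle is the projectivisation of a $U(n)$-bundle of some degree $k_j\in\{0,\dots,n-1\}$, which depends only on $w$. We call $k_j$ the *degree* of $E$ there. Put
$$\Lambda_k=\operatorname{diag}\Big(\underbrace{1-\tfrac kn,\dots,1-\tfrac kn}_{k},-\tfrac kn,\dots,-\tfrac kn\Big),\qquad \kappa_j=\tfrac14|\Lambda_{k_j}|^2=\frac{k_j(n-k_j)}{4n}.$$
Let $PD[S_j]\in H^4(Y;\mathbb R)$ be the class of a radial, compactly supported $4$-form of integral $1$ on the fibres of $N_j$. Its pairing with $[\phi_t]$ is $\operatorname{Vol}(S_j)$.

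**Definition 1.4.** A twisted bundle $E$ is *minimal* if $c_2(E)=\sum_j\kappa_j\,PD[S_j]$.

### 1.4 Moduli spaces

Let $\mathfrak M(w,\phi)$ be the set of isomorphism classes of pairs $(E,A)$, where $E$ is minimal and $A$ is a $G_2$-instanton on $E$ for $\phi$. It carries the $C^\infty$ topology.

A *meridian* is the boundary of a disc $\{z_2=0,\ r\le\rho\}$ in a fibre $X$, oriented by $\sigma$. The cocycle $c$ is trivial over the disc. So a twisted connection on $Y^*$ has a holonomy around the meridian, well defined up to conjugacy in $SU(n)$.

**Definition 1.5.** Let $\mathfrak R(w)$ be the set of isomorphism classes of flat twisted bundles $\theta$ over $Y^*$ whose holonomy around the meridian in $N_j$ is conjugate to $\exp(-i\pi\Lambda_{k_j})$ for every $j$. We call $\theta$ *rigid* if $(\mathbb R^7\otimes\mathfrak{su}(n))^\Pi=0$, where $\Pi$ acts on $\mathbb R^7$ by its linear parts and on $\mathfrak{su}(n)$ by $\operatorname{Ad}\theta$.

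The universal cover of $Y^*$ is $2$-connected, so $w$ defines a central extension $\tilde\Pi$ of $\Pi$ by $\mathbb Z_n$. Flat twisted bundles are the representations $\tilde\Pi\to SU(n)$ that send $\mathbb Z_n$ identically to the centre. Thus $\mathfrak R(w)$ is a compact Hausdorff space, computable by group theory.

Let $t_i\to0$. Connections $A_i$ on twisted bundles over $Y$ *converge to $\theta$* if, under some bundle isomorphisms over sets $\{r\ge\rho_i\}$ with $\rho_i\to0$, they converge to $\theta$ locally uniformly on $Y^*$. Holonomies then converge, so the limit is unique up to isomorphism.

### 1.5 Main statement

**Theorem 1.6.** *Given $Y$, $n$, $w$ and $K$, there are $t_0,C>0$ such that the following holds for every $t<t_0$ and every $\phi$ admissible at scale $t$.*

**I** *(the charge bound). If a twisted bundle $E$ admits a $G_2$-instanton, then*
$$\langle c_2(E)\cup[\phi_t],[Y]\rangle\ \ge\ \sum_j\frac{k_j(n-k_j)}{4n}\operatorname{Vol}(S_j)-Ct^4 .$$

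**II** *(compactness).*

1. *Every $G_2$-instanton on a minimal bundle satisfies $|F_A|\le Ct^2u^{-4}$. The space $\mathfrak M(w,\phi)$ is compact.*
2. *If $\phi_i$ is admissible at scale $t_i\to0$, every sequence $A_i\in\mathfrak M(w,\phi_i)$ has a subsequence converging to a point of $\mathfrak R(w)$.*

**III** *(classification). Suppose that every point of $\mathfrak R(w)$ is rigid.*

1. *The set $\mathfrak R(w)$ is finite, and there is a bijection*
$$\mathfrak R(w)\to\mathfrak M(w,\phi),\qquad\theta\mapsto A(\theta,\phi),$$
*such that $A(\theta,\phi)$ converges to $\theta$ as $t\to0$.*
2. *Every $A(\theta,\phi)$ is unobstructed. It is irreducible if $\theta$ is.*

**Remark 1.7.** The hypothesis of III follows from a topological condition. Suppose that $w$ evaluates to a unit of $\mathbb Z_n$ on the torus $T^2\to Y^*$ determined by two translations in $\Pi$. In any $\theta\in\mathfrak R(w)$, their lifts act by matrices whose commutator is a primitive $n$-th root of unity. Only scalars commute with two such matrices, and translations act trivially on $\mathbb R^7$. Hence every $\theta$ is rigid and irreducible.

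**Remark 1.8.** For irreducible $\theta$, the existence of $A(\theta,\phi)$ is essentially Walpuski's theorem [Wal, Theorem 1.1]. We reprove it in our setting. The new statements are I, II, and the fact that there are no other instantons.

For non-rigid flat connections we obtain only I and II. We do not compute signs, and we make no claim about invariance of the count outside the admissible structures.

### 1.6 Ideas of the proof

As in [Wan] and [K], a topological energy identity forces instantons to have a special form. Here it is not enough to show that the excess energy tends to zero. The necks can contain associative submanifolds $S^2\times S^1$ of volume comparable to $t^2$ [DPW], along which instantons might bubble. To use $\varepsilon$-regularity at scale $t$, we need an excess of order $o(t^3)$.

*Step 1.* We write $\nu$ as an average of $2$-spheres, and bound the curvature on each sphere from below using holonomy. This gives a sharp inequality for arbitrary connections on $X$, with a remainder measuring the distance from $|F|$ to $|\Lambda_k||\nu|$. Croke [Cr] used averaging of this kind for the energy of maps from projective spaces.

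*Step 2.* We apply the inequality on every fibre of every neck and compare with the energy identity for $\phi_t$. The error $\phi-\phi_t$ enters only quadratically, and the excess is $O(t^4)$. This proves I and II.

*Step 3.* On the necks, the Weitzenböck term of $L_A$ is asymptotically at most $4t^2u^{-4}$. A Hardy inequality holds there with the larger constant $24/5$. This gives uniform linear estimates without gauge fixing.

*Step 4.* For two instantons with the same rigid limit, the Laplacian on sections of $\operatorname{Hom}(E,E')$ has a small eigenvalue but no small non-zero eigenvalue. This produces a parallel isomorphism.

### 1.7 Simple examples

**Corollary 1.9.** *There are a simply connected manifold $Y$ as in Definition 1.1 and $SO(3)$-bundles $P_1,P_4$ over $Y$, with non-zero real $p_1$, that have the following property. Let $t$ be small, let $\phi$ be admissible at scale $t$, and let $m\in\{1,4\}$. Up to isomorphism there are exactly $m$ pairs $(P,A)$ in which $A$ is a $G_2$-instanton on an $SO(3)$-bundle $P$ with the same $w_2$ and real $p_1$ as $P_m$. All of them are unobstructed and have holonomy group $SO(3)$. The moduli space of $G_2$-instantons on $P_1$ is a single point.*

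Section 2 treats the Eguchi–Hanson space. Section 3 proves I and II, and Section 4 proves III and the corollary. The Appendix records standard local estimates. Constants $C$ depend only on $Y$, $n$, $w$ and $K$, and norms without a subscript are $L^2$ norms.

## 2. Preliminaries on the Eguchi–Hanson space

In this section $t=1$.

### Curvature on a sphere

We use the standard fact that, in a family of based loops, the length of the path of holonomies is at most the integral of $|F|$ over the surface swept out (see [CV]). The next lemma is classical in substance; compare [FH].

**Lemma 2.1.** *A connection on a twisted bundle of degree $k$ over $S^2$ satisfies $\int_{S^2}|F|\ge2\pi|\Lambda_k|$. Suppose moreover that $F=\Phi\beta$, where $\Phi$ is parallel, $|\Phi|=|\Lambda_k|$, and $\beta$ is a real form of integral $2\pi$. Then $i\Phi$ is conjugate to $\Lambda_k$.*

*Proof.* Sweep out $S^2$ by based loops, beginning and ending with the constant loop. The holonomies form a path in $SU(n)$ that starts at $1$ and has length at most $\int|F|$. It ends at $e^{-2\pi ik/n}$, as one sees by lifting to a $U(n)$-connection of degree $k$ and removing the trace.

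The distance between the endpoints is the minimum of $2\pi|H|$ over traceless Hermitian $H$ with $\exp(2\pi iH)=e^{-2\pi ik/n}$. Such an $H$ has eigenvalues $m_a-k/n$, with $m_a\in\mathbb Z$ and $\sum m_a=k$. Hence
$$|H|^2=\sum m_a^2-k^2/n\ \ge\ k-k^2/n=|\Lambda_k|^2,$$
with equality only if every $m_a$ is $0$ or $1$. For the second statement, the endpoint is $\exp(-2\pi\Phi)$, so we may take $H=i\Phi$. ∎

### A Crofton formula

For $b>0$, let $\Sigma_b\subset X$ be the closure of the surface
$$z=r\,(e^{i\vartheta}\cos\beta,\ e^{-i\vartheta}\sin\beta),\qquad br^2=\sin2\beta,\qquad 0<\beta<\tfrac\pi2,\quad\vartheta\in\mathbb R/\pi\mathbb Z .$$
Identify $X$ with $\mathcal O(-2)$ by $z\mapsto z\otimes z$. Then $\Sigma_b$ is the graph of the smooth section $[v]\mapsto2b^{-1}\bar v_1\bar v_2\,v\otimes v$, where $|v|=1$. So it is a sphere homotopic to $\Sigma$, and it meets $\Sigma$ in two points.

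On $\Sigma_b$ we have
$$\sigma=\cos2\beta\,d\vartheta,\quad dr/r=\cot2\beta\,d\beta,\quad g_{FS}=d\beta^2+\sin^22\beta\,d\vartheta^2,\quad\omega_{FS}=\sin2\beta\,d\vartheta\wedge d\beta .$$
Thus the induced metric and the restriction of $\omega^-$ are obtained from $g_{FS}$ and $\omega_{FS}$ by multiplying by the same factor, $u^2+r^4u^{-2}\cot^22\beta$. In particular, $\omega^-$ restricts to the area form of $\Sigma_b$.

Let $\mathbb E$ denote the average over the spheres $\Sigma'=\gamma\Sigma_b$, where $\gamma\in U(2)$ has the Haar probability measure and $b$ has the probability measure $\frac4\pi(1+b^2)^{-2}db$.

**Lemma 2.2.** *For every continuous $2$-form $\alpha$ with compact support in $X\setminus\Sigma$,*
$$\mathbb E\int_{\Sigma'}\alpha=\frac1\pi\int_X\langle\alpha,\nu\rangle .$$

*Proof.* Both sides are $U(2)$-invariant, so we may assume that $\alpha$ is invariant. By approximation we may also assume that it is smooth. Then $\alpha=f_1(u)\,du\wedge\sigma+f_2(u)\,\omega_{FS}$. Both sides vanish on $d(f_2\sigma)$, because $\nu$ is coclosed. It therefore suffices to treat $\alpha=f(u)\,du\wedge\sigma$. The parametrisation gives
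$$\int_{\Sigma_b}\alpha=-2\pi\int_1^\infty f(u)\,(1-b^2r^4)_+^{1/2}\,du .$$
Substituting $b=r^{-2}\tau(1+\tau^2)^{-1/2}$, we find
$$\frac4\pi\int_0^{r^{-2}}\frac{(1-b^2r^4)^{1/2}}{(1+b^2)^2}\,db=\frac{4}{\pi r^2}\int_0^\infty\frac{d\tau}{(1+(1+r^{-4})\tau^2)^2}=\frac1{u^2}.$$
So the left side of the formula is $-2\pi\int fu^{-2}du$. Since $\langle du\wedge\sigma,\nu\rangle=-2u^{-5}$, the right side is the same. ∎

### The sharp inequality

Write $F^+$ for the self-dual part of $F$, and $F^\nu$ for its component along $\nu$.

**Proposition 2.3.** *Every connection on a twisted bundle of degree $k$ over $X$ satisfies*
$$|\Lambda_k|\,\|\nu\|^2\le\int_X\big(|F^\nu|^2+|F^+|^2\big)^{1/2}|\nu|\le\int_X|F||\nu|. \tag{2.1}$$
*If the connection is anti-self-dual and $|F|=|\Lambda_k||\nu|$, then $F=\Phi\nu$, where $\Phi$ is parallel and $i\Phi$ is conjugate to $\Lambda_k$.*

*Proof.* Put $m=(|F^\nu|^2+|F^+|^2)^{1/2}$, and write $F^\nu=a\,\omega^-$ with $a\in\operatorname{ad}E$. Then $|F^\nu|^2=2|a|^2$.

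Let $\xi$ be the unit tangent bivector of one of the spheres at a point outside $\Sigma$. Its self-dual and anti-self-dual parts both have norm $1/\sqrt2$. Since $\omega^-(\xi)=1$ and $|\omega^-|=\sqrt2$, the anti-self-dual part is $\omega^-/2$. Hence $F(\xi)=a+F^+(\xi)$, and
$$|F(\xi)|^2\le\tfrac12m^2+2\langle a,F^+(\xi)\rangle .$$
Apply $x\le(x^2+p^2)/2p$ with $p=m/\sqrt2$. This gives $|F(\xi)|\le\alpha(\xi)$ for the continuous real $2$-form
$$\alpha=\frac m{\sqrt2}\,\omega^-+\frac{\sqrt2}m\langle a,F^+\rangle ,$$
where $\alpha=0$ at the zeros of $m$. The second summand is self-dual, so $\langle\alpha,\nu\rangle=m|\nu|$.

Since $\alpha(\xi)\ge0$, Lemma 2.2 applies to $\alpha$ by cutting off and monotone convergence. Together with Lemma 2.1 it gives
$$2\pi|\Lambda_k|\le\mathbb E\int_{\Sigma'}|F(\xi)|\le\frac1\pi\int_Xm|\nu| .$$
By (1.1), this is (2.1).

Under the additional hypotheses, equality holds throughout (2.1) and $F^+=0$. Hence $F=F^\nu=\Phi\nu$ with $|\Phi|=|\Lambda_k|$. The Bianchi identity reads $d_A\Phi\wedge\nu=0$. As $\nu$ is non-degenerate, $d_A\Phi=0$. Now apply Lemma 2.1 on $\Sigma$. ∎

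We need a version on a bounded region, with no boundary condition.

**Corollary 2.4.** *For $R\ge2$, every connection on a twisted bundle of degree $k$ over $\{r\le R\}\subset X$ satisfies*
$$\int_{r\le R}|F|^2\ \ge\ 2\pi^2|\Lambda_k|^2+\int_{r\le R/2}\big(|F|-|\Lambda_k||\nu|\big)^2+\frac12\int_{R/2\le r\le R}|F|^2-CR^{-4}.$$

*Proof.* Choose a smooth increasing function $p:[0,\infty)\to[0,R)$ such that $p(r)=r$ for $r\le R/2$, and $p'(r)$ is comparable to $(R/r)^2$ for $r\ge R/2$, uniformly in $R$. Denote the corresponding radial map $X\to\{r<R\}$ also by $p$.

On $\{r\ge R/2\}$ the metric is uniformly comparable to the flat one. There we have $|p^*F|\le C(R/r)^2\,|F|\circ p$ and $|\nu|\le Cr^{-4}$. Write $W=\{R/2\le r\le R\}$. Changing variables from $r$ to $p$, we get
$$\int_{r\ge R/2}|p^*F||\nu|\le CR^{-1}\int_{R/2}^R\int_{\mathbb{RP}^3}|F|\,dp\le CR^{-4}\int_W|F|\le CR^{-2}\|F\|_{L^2(W)} .$$
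Apply (2.1) to the pulled-back connection:
$$\int_{r\le R/2}|F||\nu|\ge|\Lambda_k|\|\nu\|^2-CR^{-2}\|F\|_{L^2(W)} .$$
Expanding the square now gives
$$\int_{r\le R/2}\big(|F|-|\Lambda_k||\nu|\big)^2\le\int_{r\le R/2}|F|^2-|\Lambda_k|^2\|\nu\|^2+CR^{-2}\|F\|_{L^2(W)} .$$
The last term is at most $\frac12\|F\|^2_{L^2(W)}+CR^{-4}$. ∎

### Two Hardy inequalities

**Lemma 2.5.** *Every compactly supported Lipschitz function $f$ on $X$ satisfies*
$$\int|df|^2\ge\frac{24}5\int u^{-4}f^2,\qquad\int|df|^2\ge\int u^{-2}f^2 .$$

*Proof.* For a smooth function $h>0$, integration by parts gives $\int|df|^2\ge\int h^{-1}(\Delta h)f^2$, where $\Delta=d^*d$. On functions of $x=u^2\ge1$,
$$\Delta h=-\frac4x\big((x^2-1)h'\big)' .$$
For $h=x^{-1/2}$ we get $\Delta h/h=x^{-1}+3x^{-3}$, which proves the second inequality. For $h=(3x+2)^{-1}$ we get
$$\frac{\Delta h}h=\frac{24(2x+3)}{x(3x+2)^2}\ge\frac{24}{5x^2},$$
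because $5x(2x+3)-(3x+2)^2=(x-1)(x+4)\ge0$. ∎

## 3. The energy identity and proof of Theorem 1.6 I, II

### The excess energy

Let $A$ be a connection on a twisted bundle $E$ over $Y$. Until the end of the next proof, norms refer to $g_t$. On a neck write $F=F_V+F_\perp$, where $F_V$ is the component with both indices along the fibre $X$. Define functions $f_t,q\ge0$ as follows. On $N_j\cap\{r\le\zeta/2\}$, put
$$f_t=|\Lambda_{k_j}||\nu|,\qquad q^2=(|F_V|-f_t)^2+|F_\perp|^2 .$$
Elsewhere put $f_t=0$ and $q=|F|$. Then
$$|F|\le f_t+q,\qquad f_t\le Ct^2u^{-4}\le Ct^{-2}. \tag{3.1}$$

**Proposition 3.1.** *Let $t$ be small, independently of $E$. If $A$ is a $G_2$-instanton for a structure $\phi$ admissible at scale $t$, then*
$$\tfrac14\|q\|^2\le8\pi^2\Big(\langle c_2(E)\cup[\phi_t],[Y]\rangle-\sum_j\kappa_j\operatorname{Vol}(S_j)\Big)+Ct^4 .$$

*Proof.* The energy in dimension four is scale invariant. Apply Corollary 2.4 with $R=\zeta/t$ to every fibre of every neck, and integrate over $S_j$. Adding the energy of $F_\perp$ and the energy outside the necks, we obtain
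$$\|F\|^2\ge8\pi^2\sum_j\kappa_j\operatorname{Vol}(S_j)+\tfrac12\|q\|^2-Ct^4. \tag{3.2}$$

Let $\pi_7^t$ be the projection onto $\Lambda^2_7$ defined by $\phi_t$. Pointwise,
$$\operatorname{tr}(F\wedge F)\wedge\phi_t=(|F|^2-3|\pi_7^tF|^2)\operatorname{vol}.$$
Since $\phi_t$ is closed,
$$\|F\|^2=8\pi^2\langle c_2(E)\cup[\phi_t],[Y]\rangle+3\|\pi_7^tF\|^2. \tag{3.3}$$

The $\Lambda^2_7$-component of $F$ with respect to $\phi$ vanishes, so $|\pi_7^tF|\le C|\phi-\phi_t||F|$. By (3.1) and (1.2),
$$\|\pi_7^tF\|^2\le Ct^{-4}\|\phi-\phi_t\|^2+C\|\phi-\phi_t\|_{C^0}^2\|q\|^2\le Ct^4+Ct\|q\|^2 .$$
Combine this with (3.2) and (3.3), and absorb the term $Ct\|q\|^2$. ∎

*Proof of Theorem 1.6 I and II.1.* Part I follows from $\|q\|^2\ge0$. If $E$ is minimal, Proposition 3.1 gives
$$\|q\|^2\le Ct^4. \tag{3.4}$$

The metrics $g_\phi$ and $g_t$ are uniformly equivalent. Let $x\in Y$ and $\rho=\delta u(x)$, with $\delta$ small. By (3.1), (3.4) and $u\ge t$,
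$$\rho^{-3}\int_{B_\rho(x)}|F|^2\le C\rho^4t^4u(x)^{-8}+C\rho^{-3}t^4\le C\delta^4+C\delta^{-3}t .$$
Fix $\delta$, and then $t_0$, so that this is below the threshold in Lemma 5.1(1). Instantons are Yang–Mills connections, so that lemma gives $|F|^2\le C(t^4u^{-8}+t^4u^{-7})$. Since $u$ is bounded, we conclude that
$$|F_A|\le Ct^2u^{-4},\qquad|\nabla_AF_A|\le Cu^{-3}. \tag{3.5}$$

For fixed $t$, (3.5) is a uniform curvature bound. Uhlenbeck's theorem and elliptic regularity then show that $\mathfrak M(w,\phi)$ is compact. ∎

### Limits at scale $t$

In the rest of this section, $\phi_i$ is admissible at scale $t_i\to0$ and $A_i\in\mathfrak M(w,\phi_i)$.

Let $x_i\in N_j$ satisfy $u(x_i)\le Rt_i$ for a fixed $R$. Lift to $\mathbb R^3\times X$, translate the $\mathbb R^3$-coordinate of $x_i$ to $0$, and rescale by $t_i^{-1}$. We obtain connections on an exhaustion of $\mathbb R^3\times X_1$.

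**Lemma 3.2.** *After passing to a subsequence and changing gauge, the rescaled connections and their curvatures converge locally uniformly. The limit has curvature $\Phi\nu$, where $\Phi$ is parallel along each fibre $X$ and $i\Phi$ is conjugate to $\Lambda_{k_j}$.*

*Proof.* By (3.5) the rescaled curvatures are bounded. Uhlenbeck's theorem gives a subsequence converging weakly in $W^{1,p}_{loc}$, with $p>14$, and hence locally uniformly.

By (1.2), the rescaled $G_2$-structures converge in $W^{1,14}_{loc}$ to the product structure. The derivative bound in (3.5) therefore bounds the curvatures in $W^{1,14}_{loc}$. So they too converge locally uniformly. The limit is a $G_2$-instanton, and is smooth in a suitable gauge.

Rescaling multiplies $\|q\|^2$ by $t_i^{-3}$, so by (3.4) it tends to zero. The limit thus has $F_\perp=0$ and $|F_V|=|\Lambda_{k_j}||\nu|$. A $G_2$-instanton with $F_\perp=0$ is anti-self-dual on each fibre. Now apply Proposition 2.3. ∎

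*Proof of Theorem 1.6 II.2.* By (3.5), $F_{A_i}\to0$ locally uniformly on $Y^*$. So a subsequence converges to a flat twisted bundle $\theta$. It remains to find the holonomy of $\theta$ around the meridians.

Fix a disc $\{z_2=0\}$ in a fibre of $N_j$, and let $h_i(\rho)$ be the holonomy of $A_i$ around its circle $\{r=\rho\}$. By Lemma 3.2, after passing to a subsequence, the conjugacy class of $h_i(Rt_i)$ converges for each $R$ to that of
$$\exp\big(-i\pi(1-(1+R^4)^{-1/2})\Lambda_{k_j}\big).$$
The area form of the disc is $u\,du\wedge\sigma$. By (3.5), the distance between the conjugacy classes of $h_i(Rt_i)$ and $h_i(\zeta)$ is at most
$$C\int_{Rt_i}^\infty t_i^2u^{-3}du\le CR^{-2}.$$
Let $i\to\infty$ and then $R\to\infty$. This shows that $\theta\in\mathfrak R(w)$. ∎

## 4. Linear estimates and proof of Theorem 1.6 III

### The Weitzenböck term

Let $\phi$ be admissible at scale $t$. Norms now refer to $g_\phi$. Let $B$ be a metric connection on a vector bundle $H$. Under the identification of the spinor bundle with $\Lambda^0\oplus\Lambda^1$, the operator $L_B$ is the twisted Dirac operator. The scalar curvature vanishes, so
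$$\|L_Bs\|^2=\|\nabla_Bs\|^2+\int\langle\mathcal F_Bs,s\rangle,\qquad\mathcal F_B=\sum_{a<b}e_a\cdot e_b\cdot F_B(e_a,e_b). \tag{4.1}$$
We call $B$ *subcritical* if the operator norm of $\mathcal F_B$ satisfies
$$|\mathcal F_B|\le4t^2u^{-4}+\tfrac1{32}u^{-2}. \tag{4.2}$$

On $\mathbb R^3\times X_t$, the form $\nu$ is $2t^2u^{-4}$ times a sum of two unit simple $2$-forms. If $i\Phi$ and $i\Phi'$ are conjugate to $\Lambda_k$, the map $s\mapsto\Phi's-s\Phi$ is normal with eigenvalues in $\{0,\pm i\}$. Therefore
$$F_B\,s=(\Phi's-s\Phi)\,\nu\quad\Longrightarrow\quad|\mathcal F_B|\le4t^2u^{-4}. \tag{4.3}$$

**Lemma 4.1.** *For small $t$ and any $(E,A),(E',A')\in\mathfrak M(w,\phi)$, the induced connection $B$ on $\operatorname{Hom}(E,E')$ is subcritical.*

*Proof.* Suppose that (4.2) fails at points $x_i$, along a sequence with $t_i\to0$. By (3.5), $|\mathcal F_{B_i}|\le Ct_i^2u^{-4}$, so $u(x_i)/t_i$ is bounded. Apply Lemma 3.2 to both $A_i$ and $A_i'$. In the limit, $|\mathcal F|\ge4u^{-4}+\frac1{32}u^{-2}$ at some point of $\mathbb R^3\times X_1$. This contradicts (4.3). ∎

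**Lemma 4.2.** *For small $t$, every subcritical $B$ satisfies*
$$\|\nabla_Bs\|+\|s/u\|\le C(\|L_Bs\|+\|s\|). \tag{4.4}$$
*Suppose that $t_i\to0$, that the $B_i$ are subcritical, and that they converge to a flat connection on $Y^*$. If $\|s_i\|=1$ and $\|L_{B_i}s_i\|\to0$, then a subsequence of $s_i$ converges in $L^2_{loc}(Y^*)$ to a parallel section of norm $1$.*

*Proof.* Let $f$ be a Lipschitz function on $Y$. Apply Lemma 2.5, rescaled, to $\chi(2r/\zeta)f$ on each fibre of the necks. The metrics $g_\phi$ and $g_t$ agree up to a factor $1+O(t^{1/2})$, and $4\cdot\frac5{24}<\frac78$. So for small $t$,
$$\int4t^2u^{-4}f^2\le\tfrac78\|df\|^2+C\|f\|^2,\qquad\int u^{-2}f^2\le2\|df\|^2+C\|f\|^2 .$$
Take $f=|s|$ and use Kato's inequality. Then (4.1) and (4.2) give $\|L_Bs\|^2\ge\frac1{16}\|\nabla_Bs\|^2-C\|s\|^2$, and (4.4) follows.

For the second statement, (4.4) bounds $\|\nabla_{B_i}s_i\|$ and $\|s_i/u\|$. By the Kato and Sobolev inequalities, $s_i$ is bounded in $L^{14/5}_{loc}(Y^*)$. The Levi-Civita connections differ from the flat one by terms bounded in $L^{14}_{loc}(Y^*)$. Hence $s_i$ is bounded in $W^{1,2}_{loc}(Y^*)$ for the flat metric.

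A subsequence converges to some $s$, weakly in $W^{1,2}_{loc}$ and strongly in $L^2_{loc}$. Since
$$\|s_i\|_{L^2(r\le\rho)}\le C(\rho+t_i), \tag{4.5}$$
we have $\|s\|=1$. Also $s/r\in L^2$.

The limit solves $Ls=0$ weakly for the flat structure and the flat connection, so it is smooth. Put $\eta_\rho=1-\chi(r/\rho)$. The flat case of (4.1) gives
$$\|\nabla(\eta_\rho s)\|^2=\|L(\eta_\rho s)\|^2\le C\int_{\rho\le r\le2\rho}r^{-2}|s|^2 .$$
The right side tends to $0$ as $\rho\to0$, so $s$ is parallel. ∎

Parallel sections over $Y^*$ correspond to $\Pi$-invariant vectors. We have $(\mathbb R^7)^\Pi=0$, because $\pi_1(Y)$ is finite. So for rigid $\theta$ there are no non-zero parallel $1$-forms with values in $\operatorname{End}\theta=\mathbb C\oplus(\operatorname{ad}\theta\otimes\mathbb C)$.

### Uniqueness

**Proposition 4.3.** *Let $\phi_i$ be admissible at scale $t_i\to0$. Suppose that $(E_i,A_i)$ and $(E_i',A_i')$ lie in $\mathfrak M(w,\phi_i)$ and converge to the same rigid $\theta$. Then for large $i$ they are isomorphic and unobstructed. They are irreducible if $\theta$ is.*

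*Proof.* Let $B_i$ be the connection on $\operatorname{Hom}(E_i,E_i')$. It is subcritical by Lemma 4.1, and it converges to the flat connection on $\operatorname{End}\theta$. By Lemma 4.2 and rigidity, there is a constant $C_0$ such that for large $i$ and all $1$-forms $a$,
$$\|a\|\le C_0\|L_{B_i}(0,a)\|. \tag{4.6}$$
The same argument with $A_i'=A_i$ shows that $A_i$ is unobstructed. Lemma 4.2 also shows that non-zero parallel sections of $\operatorname{ad}E_i$, for infinitely many $i$, would give one of $\operatorname{ad}\theta$. This proves the statement about irreducibility.

Suppose that $d_{B_i}^*d_{B_i}s=\lambda s$, with $\lambda>0$ and $\|s\|=1$. Put $a=d_{B_i}s$. Since $\psi_i\wedge F_{B_i}=0$, we have $L_{B_i}(0,a)=(\lambda s,0)$. Then (4.6) gives $\lambda^{1/2}\le C_0\lambda$. So every non-zero eigenvalue of $d_{B_i}^*d_{B_i}$ on sections is at least $C_0^{-2}$.

The identifications of the two bundles with $\theta$ give isomorphisms $\iota_i:E_i\to E_i'$ over an exhaustion of $Y^*$, with $d_{B_i}\iota_i\to0$ locally uniformly. Put $v_i=\eta_\rho\iota_i$. The set $\{r\le2\rho\}$ has volume $O(\rho^4)$. So, for fixed $\rho$ and $i\to\infty$,
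$$\|d_{B_i}v_i\|\le C\rho+o(1),\qquad\|v_i^*v_i-1\|_{L^1}\le C\rho^4 .$$

Let $s_i$ be the $L^2$-projection of $v_i$ onto the parallel sections. The spectral gap gives $\|s_i-v_i\|\le C_0(C\rho+o(1))$. Hence $\|s_i^*s_i-1\|_{L^1}$ is as small as we wish if $\rho$ is small and $i$ is large. The function $|s_i^*s_i-1|$ is constant on $Y$, and the volume of $Y$ is bounded below. So $s_i$ is invertible everywhere.

The section $s_i(s_i^*s_i)^{-1/2}$ is parallel and unitary, so its determinant is constant. Multiplying it by a suitable constant gives an isomorphism $(E_i,A_i)\cong(E_i',A_i')$. ∎

### Existence

The approximate solution is that of [Wal]. Let $\theta\in\mathfrak R(w)$. On the cover $\mathbb R^3\times(X\setminus\Sigma)$ of the region near $S_j$, the holonomy around the circles $e^{is}z$ defines a parallel automorphism $h$ of $\theta$. There is a unique parallel section $\Phi$ of $\operatorname{ad}\theta$ such that $i\Phi$ is conjugate to $\Lambda_{k_j}$ and $\exp(\pi\Phi)=h$.

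If an element of $G_j$ reverses $\sigma$, it reverses the orientation of $\Sigma$, so $k_j\in\{0,n/2\}$. It then sends $h$ to $h^{-1}$ and $\Phi$ to $-\Phi$. Thus $\Phi\sigma$ descends to $Y^*$ in every case. Define
$$A_t=\theta+\chi(r/\zeta)\,t^2u^{-2}\,\Phi\sigma. \tag{4.7}$$

**Lemma 4.4.** *The connection $A_t$ extends smoothly to a minimal twisted bundle $E_\theta$ over $Y$, which is independent of $t$. For small $t$, the connection on $\operatorname{ad}E_\theta$ is subcritical. The parallel sections of $\operatorname{ad}\theta$ extend to $A_t$-parallel sections.*

*Proof.* Near a point of $D$, trivialise $c$, and let $\vartheta$ be the argument of a fibre coordinate of $\mathcal O(-2)$. Then $\sigma-\frac12d\vartheta$ is smooth across $D$. There is a gauge in which $\Phi$ is constant and $\theta=d-\frac12\Phi\,d\vartheta$. In this gauge,
$$A_t=d-\tfrac12(1-t^2u^{-2})\,\Phi\,d\vartheta+\text{smooth terms}.$$
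This is smooth, since $1-t^2u^{-2}$ is a smooth multiple of $r^4$, and $r^4d\vartheta$ is smooth. A gauge transformation defined off $D$ between two smooth connections extends smoothly across $D$. So the local extensions patch together.

The curvature is $\Phi\nu'$, where $\nu'=d(\chi(r/\zeta)t^2u^{-2}\sigma)$ is a form on the fibres. By Stokes' theorem, $\int_X\nu'\wedge\nu'=\int_X\nu\wedge\nu=-2\pi^2$. Thus $\operatorname{tr}F\wedge F$ is a radial form with fibre integral $2\pi^2|\Lambda_{k_j}|^2=8\pi^2\kappa_j$. Hence $E_\theta$ is minimal.

The curvature equals $\Phi\nu$ on the necks and is $O(t^2)$ elsewhere. So (4.2) follows from (4.3) and (1.2). Finally, a parallel section of $\operatorname{ad}\theta$ commutes with $h$, and hence with $\Phi$. It is therefore $A_t$-parallel, and constant in the gauge above. ∎

**Proposition 4.5.** *Let $\theta\in\mathfrak R(w)$ be rigid. For small $t$ and every $\phi$ admissible at scale $t$, there is a $G_2$-instanton $A(\theta,\phi)=A_t+a$ on $E_\theta$ with $u|a|\le Ct^{1/2}$. In particular, it converges to $\theta$ as $t\to0$.*

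*Proof.* Write $L=L_{A_t}$, and let $\mathcal K\subset\Omega^0(\operatorname{ad}E_\theta)$ be the space of parallel sections that come from $\operatorname{ad}\theta$. We claim that for small $t$,
$$\|s/u\|\le C\|Ls\|\qquad\text{for all }s\perp\mathcal K. \tag{4.8}$$
If not, (4.4) and Lemma 4.2 give a non-zero parallel limit over $Y^*$. Its $1$-form part vanishes by rigidity, so it lies in $\mathcal K$. By (4.5) it is also orthogonal to $\mathcal K$. This is a contradiction.

Thus $\ker L=\mathcal K$. By self-adjointness, every $1$-form is $Ls$ for a unique $s\perp\mathcal K$. On continuous sections, define the norms
$$\|s\|_{\mathcal X}=\sup u|s|+t^{-3/2}\|s/u\|,\qquad\|f\|_{\mathcal Y}=\sup u^2|f|+t^{-3/2}\|f\| .$$
By (4.8) and Lemma 5.1(2), we have $\|s\|_{\mathcal X}\le C\|Ls\|_{\mathcal Y}$ for $s\perp\mathcal K$.

For $s=(\xi,a)$, consider the system
$$d_{A_t}^*a=0,\qquad*(\psi\wedge F_{A_t+a})+d_{A_t+a}\xi=0. \tag{4.9}$$
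It has the form $Ls+e+Q(s)=0$, with the $1$-forms
$$e=*(\psi\wedge F_{A_t}),\qquad Q(s)=*(\psi\wedge a\wedge a)+[a,\xi].$$

On the necks, $A_t$ is an instanton for $\phi_t$. Hence $|e|\le C(|\phi-\phi_t|\,t^2u^{-4}+t^2)$ on $Y$. By (1.2), $\|e\|\le Ct^2$ and $u^2|e|\le Ct^{1/2}$. So $\|e\|_{\mathcal Y}\le Ct^{1/2}$. Since $Q$ is pointwise quadratic,
$$\|Q(s)-Q(s')\|_{\mathcal Y}\le C(\|s\|_{\mathcal X}+\|s'\|_{\mathcal X})\|s-s'\|_{\mathcal X}.$$

For small $t$, the map $s\mapsto-L^{-1}(e+Q(s))$ is therefore a contraction on a ball of radius $Ct^{1/2}$. Its fixed point is smooth by elliptic regularity.

Apply $d_{A_t+a}^*$ to the second equation of (4.9). The Bianchi identity and $d\psi=0$ give $d^*_{A_t+a}d_{A_t+a}\xi=0$. Hence $d_{A_t+a}\xi=0$, and $A_t+a$ is an instanton. ∎

### Proof of the classification and of the example

*Proof of Theorem 1.6 III.* By Hodge theory and the Bochner formula on the flat orbifold,
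$$H^1(\tilde\Pi;\operatorname{Ad}\theta)=H^1(\Pi;\operatorname{Ad}\theta)\cong(\mathbb R^7\otimes\mathfrak{su}(n))^\Pi .$$
A representation for which this group vanishes is isolated up to conjugacy [We]. So the compact space $\mathfrak R(w)$ is finite.

Proposition 4.5 now defines the map $\theta\mapsto A(\theta,\phi)$ for all small $t$. It is injective for small $t$, because limits are unique.

Suppose that it fails to be surjective along a sequence with $t_i\to0$, and choose $A_i$ outside its image. By II.2, a subsequence converges to some $\theta\in\mathfrak R(w)$. By Proposition 4.3, $A_i$ is isomorphic to $A(\theta,\phi_i)$ for large $i$. This is a contradiction.

Statement III.2 also follows from Proposition 4.3. ∎

*Proof of Corollary 1.9.*

**Step 1: the manifold.** Take
$$\phi_0=dx^{123}+dx^{145}+dx^{167}+dx^{246}-dx^{257}-dx^{347}-dx^{356}.$$
Write $\mathsf a(x)=-x$ and $\mathsf b(x)=\frac12-x$. Define five involutions of $\mathbb R^7$ coordinatewise, with a dot denoting the identity:
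$$\begin{array}{c|ccccccc}&x_1&x_2&x_3&x_4&x_5&x_6&x_7\\\hline
\gamma_1&\cdot&\cdot&\cdot&\mathsf a&\mathsf a&\mathsf a&\mathsf a\\
\gamma_2&\cdot&\cdot&\cdot&\mathsf b&\mathsf b&\mathsf b&\mathsf a\\
\gamma_3&\cdot&\mathsf a&\mathsf a&\cdot&\cdot&\mathsf a&\mathsf b\\
\gamma_4&\cdot&\mathsf b&\mathsf a&\cdot&\cdot&\mathsf b&\mathsf b\\
\gamma_5&\mathsf a&\cdot&\mathsf b&\cdot&\mathsf b&\cdot&\mathsf b\end{array}$$
They preserve $\phi_0$, and they commute on $T^7=\mathbb R^7/\mathbb Z^7$. Let $\Pi$ be the group generated by them and the unit translations $\tau_1,\dots,\tau_7$.

A product $\gamma_1^{p_1}\cdots\gamma_5^{p_5}$ has a fixed point on $T^7$ exactly when no coordinate contains an odd number of both letters. This means that the following six expressions vanish modulo $2$:
$$p_3p_4,\quad(p_3+p_4)p_5,\quad p_1p_2,\quad p_1(p_2+p_5),\quad(p_1+p_3)(p_2+p_4),\quad(p_1+p_2)(p_3+p_4+p_5).$$
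The first three and the last force at most one $p_i$ to be odd. So $\Pi/\mathbb Z^7\cong\mathbb Z_2^5$, its only non-trivial elements with fixed points are the $\gamma_i$, and their fixed $3$-tori are disjoint.

All linear parts are diagonal. So Definition 1.1 is satisfied if, along each $S_j$, we take $y^1$ to be any coordinate tangent to $S_j$.

Call an element of $\Pi$ that fixes a $3$-plane a *reflection*. The reflections represent the meridians, and $\pi_1(Y)$ is the quotient of $\Pi$ by the subgroup they generate. If $\gamma_i$ reverses $x_m$, then $\tau_m\gamma_i$ is a reflection. Every coordinate is reversed by some $\gamma_i$, so the reflections generate $\Pi$. Thus $Y$ is simply connected.

**Step 2: the bundles.** Regard $SU(2)$ as the unit quaternions, and fix $\mathbf q\in\{1,\mathbf j\}$. Define $\varrho:\Pi\to SO(3)=SU(2)/\pm1$ to be trivial on $\mathbb Z^7$, with
$$\gamma_1\mapsto\mathbf i,\qquad\gamma_2,\gamma_3\mapsto1,\qquad\gamma_4\mapsto\mathbf j,\qquad\gamma_5\mapsto\mathbf q .$$
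The flat $SO(3)$-bundle defined by $\varrho$ extends over every neck whose meridian is sent to $1$.

For the other necks we need the stabilisers of the fixed tori. A product preserves a fixed torus of $\gamma_i$ exactly when it has an even number of $\mathsf b$'s in each coordinate where $\gamma_i$ has $\mathsf a$, and an even number of $\mathsf a$'s in each coordinate where $\gamma_i$ has $\mathsf b$. For $\gamma_1,\gamma_4,\gamma_5$ the stabilisers in $\mathbb Z_2^5$ are therefore
$$\langle\gamma_1\rangle,\qquad\langle\gamma_4\rangle,\qquad\langle\gamma_5,\gamma_3\gamma_4\rangle .$$
Here $\gamma_3\gamma_4$ is a translation along the fixed tori of $\gamma_5$, and it is sent to $\mathbf j$.

So on each neck with non-trivial meridian, $\sigma$ is globally defined and the holonomy group is generated by the meridian. Choose a parallel $\Phi$ along its axis of rotation, with $i\Phi$ conjugate to $\operatorname{diag}(\frac12,-\frac12)$. Formula (4.7) and the proof of Lemma 4.4 then extend the bundle over these necks too.

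Call the resulting $SO(3)$-bundle $P_1$ if $\mathbf q=1$, and $P_4$ if $\mathbf q=\mathbf j$. Let $w$ be its second Stiefel–Whitney class. Then $k_j=1$ exactly on the necks with non-trivial meridian, and $\varrho$ lifts to a point $\theta_0\in\mathfrak R(w)$. The bundle is minimal, so
$$p_1=-4c_2=-\tfrac12\sum_{k_j=1}PD[S_j]\ne0 .$$
Since $H^1(Y;\mathbb Z_2)=0$, the pairs $(P,A)$ in the corollary are exactly the points of $\mathfrak M(w,\phi)$.

The translations $\gamma_1\gamma_2$ and $\gamma_3\gamma_4$ are sent to $\mathbf i$ and $\mathbf j$, which anticommute. By Remark 1.7, every point of $\mathfrak R(w)$ is rigid and irreducible.

**Step 3: the count.** The representation $\theta_0$ identifies $\tilde\Pi$ with the group of pairs $(g,x)\in\Pi\times SU(2)$ in which $x$ lifts $\varrho(g)$. For a reflection $g$ with $k_j=0$, the meridian condition says that $(g,1)$ acts trivially. For $k_j=1$ the condition is automatic, because $(g,x)^2=(1,-1)$.

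Each of $x_2,\dots,x_7$ is reversed by $\gamma_2$ or $\gamma_3$. Hence every $\theta\in\mathfrak R(w)$ is trivial on $(\gamma_2,1)$, $(\gamma_3,1)$ and $(\tau_m,1)$ for $m\ge2$. The quotient of $\Pi$ by the corresponding normal subgroup is
$$\langle\gamma_1,\gamma_4\rangle\times\langle\gamma_5,\tau_1\gamma_5\rangle\cong\mathbb Z_2^2\times(\mathbb Z_2*\mathbb Z_2).$$

The images of $(\gamma_1,\mathbf i)$ and $(\gamma_4,\mathbf j)$ anticommute and square to $-1$. After conjugation they are $\mathbf i$ and $\mathbf j$, and the only remaining freedom is conjugation by $\pm1$. The images of $(\gamma_5,\mathbf q)$ and $(\tau_1\gamma_5,\mathbf q)$ commute or anticommute with $\mathbf i$ and $\mathbf j$ exactly as $\mathbf q$ does. So each of them is $\pm\mathbf q$.

If $\mathbf q=1$, the meridian condition forces both signs to be $+$, so $\mathfrak R(w)$ has one point. If $\mathbf q=\mathbf j$, all four choices of sign occur, as twists of $\theta_0$ by the characters of $\mathbb Z_2*\mathbb Z_2$. They are pairwise non-conjugate, so $\mathfrak R(w)$ has four points.

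Theorem 1.6 III now gives the stated numbers of instantons, all irreducible and unobstructed. When $\mathbf q=1$, the instanton lives on $P_1$ by Proposition 4.5. Since $Y$ is simply connected, each holonomy group is a connected subgroup of $SO(3)$. It fixes no non-zero vector, so it is $SO(3)$. ∎

## 5. Appendix

### Local estimates at scale $u$

**Lemma 5.1.** *There are $\delta_0,\varepsilon_0>0$ such that the following holds for small $t$ and every $\phi$ admissible at scale $t$.*

1. *Let $\rho\le\delta_0u(x)$, and let $A$ be a Yang–Mills connection on a twisted bundle with $\varepsilon=\rho^{-3}\int_{B_\rho(x)}|F_A|^2\le\varepsilon_0$. Then*
$$\rho^4|F_A|^2(x)+\rho^6|\nabla_AF_A|^2(x)\le C\varepsilon .$$
2. *If $|F_B|\le Cu^{-2}$, then*
$$\sup u|s|\le C\big(\sup u^2|L_Bs|+t^{-3/2}\|s/u\|\big).$$

*Proof.* If $\delta$ is small, then on the ball of radius $\delta u(x)$ about $x$ the function $u$ is comparable to $u(x)$, and $g_t$ is as close to a Euclidean metric as we wish. Both statements are uniform in $x$ and in small $t$. By (1.2), $g_\phi$ is also $C^0$-close to a Euclidean metric there.

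The metric $g_\phi$ is Ricci-flat. Anderson's theorem [An] says that a Ricci-flat ball, all of whose sub-balls have nearly Euclidean volume, has harmonic radius at its centre comparable to its radius. The Einstein equation then bounds all derivatives of the metric in harmonic coordinates. So $g_\phi$ has uniformly bounded geometry at scale $\delta_0u$, for some $\delta_0>0$.

The bound on $F_A$ in (1) is now the $\varepsilon$-regularity theorem [N], [T, Theorem 2.2.1]. The bound on $\nabla_AF_A$ follows by elliptic regularity in Coulomb gauge.

For (2), rescale the ball $U$ of radius $\delta_0u(x)$ to unit size, and use a radial gauge. The connection form is bounded. Interior $L^p$ estimates for the Dirac operator, with $p>7$, give
$$|s|(x)\le C\Big(u(x)\sup_U|L_Bs|+u(x)^{-7/2}\|s\|_{L^2(U)}\Big).$$
Multiply by $u(x)$ and use $u\ge t$. ∎

### Compactness for twisted connections

We have used Uhlenbeck's theorem [U] in the following form. A sequence of connections with locally uniformly bounded curvature has a subsequence that converges weakly in $W^{1,p}_{loc}$, for any fixed finite $p>7$, after bundle isomorphisms over an exhaustion. The proof uses only local gauges and the convergence of transition functions. It applies unchanged to twisted bundles, since the cocycle $c$ is fixed.
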